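\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,booktabs,hyperref}

\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}
\setlist[enumerate,1]{label=\textnormal{(\roman*)}}

\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\K}{\mathbb K}
\newcommand{\Q}{\mathbb Q}\newcommand{\OO}{\mathbb O}
\newcommand{\bG}{\mathbf G}\newcommand{\bM}{\mathbf M}\newcommand{\bA}{\mathbf A}
\newcommand{\fa}{\mathfrak a}\newcommand{\fb}{\mathfrak b}\newcommand{\fc}{\mathfrak c}
\newcommand{\fg}{\mathfrak g}\newcommand{\fri}{\mathfrak i}\newcommand{\fl}{\mathfrak l}
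\newcommand{\fm}{\mathfrak m}\newcommand{\fo}{\mathfrak o}\newcommand{\fu}{\mathfrak u}
\newcommand{\fw}{\mathfrak w}\newcommand{\fx}{\mathfrak x}\newcommand{\fy}{\mathfrak y}
\newcommand{\fz}{\mathfrak z}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}\newcommand{\cJ}{\mathcal J}\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}\newcommand{\cU}{\mathcal U}\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\WO}{WO}\DeclareMathOperator{\WS}{WS}
\DeclareMathOperator{\Ann}{Ann}\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\GK}{GKdim}\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ad}{ad}\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Exp}{Exp}\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Sp}{Sp}\DeclareMathOperator{\V}{V}

\begin{document}

\title[Eulerianity and a local--global principle]{Eulerianity and a local--global principle for Fourier coefficients of automorphic forms}
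\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, up to a finite multiplicity, when a neutral Fourier--Jacobi coefficient of an automorphic representation is an Euler product, for every nilpotent orbit that is principal in a Levi subgroup. This happens exactly when the orbit is maximal in the global wave-front set, and exactly when its closure is the associated variety of the archimedean annihilator. The main tool is a hidden symmetry of Fourier coefficients under the finite $W$-algebra, which holds for all reductive groups and all orbits. As applications, we show that coefficients of cusp forms can factorize only for distinguished orbits, and that minimal and next-to-minimal automorphic functions on $E_7$ and $E_8$ are automatically finite under the center of the enveloping algebra.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

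The Fourier coefficients of a Hecke eigenform on the upper half-plane are multiplicative. On a quasi-split group the same role is played by the generic Whittaker coefficient, which is an Euler product because local Whittaker models are unique \cite{Sh}. Groups of higher rank have many other Fourier coefficients, indexed by nilpotent orbits, and both integral representations of $L$-functions and instanton expansions in string theory depend on knowing which of them factorize.

Gourevitch, Gustafsson, Kleinschmidt, Persson and Sahi studied this question in \cite{Eul}. They proved that Eulerianity passes between all Fourier--Jacobi coefficients attached to a maximal orbit. They established it for the discrete spectrum of $\GL_n$ and for several families of small representations, and they expected it to hold more widely. Two basic questions remain. Can a coefficient that is not maximal factorize? And how is a maximal orbit related to the local components of the representation?

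On the second question, one inclusion is classical: by Matumoto's theorem \cite{Ma}, every orbit that supports a non-zero coefficient lies in the associated variety of the archimedean annihilator. This is the usual way to prove that coefficients vanish, see for example \cite{MS}. As \cite{Eul} points out, the local orbit can be strictly larger than the global one. Results in the opposite direction have mostly relied on a notion of rank, as in the work of Howe and Li on singular forms \cite{Ho,Li} and of Kobayashi and Savin on minimal representations \cite{KS}, or on a classification, as for the discrete spectrum of $\GL_n$ \cite{Gi}. We answer both questions for all orbits that are principal in a Levi subgroup, and obtain a constraint for arbitrary orbits. To state the results we need some terminology, which is detailed in \S\ref{sec:prel}.

Let $\bG$ be a connected reductive group over a number field $\K$, with Lie algebra $\fg$, and put $G=\bG(\A)$ and $\Gamma=\bG(\K)$. A Whittaker pair $(H,\varphi)\in\fg\times\fg^*$ and a maximal isotropic subspace $\fri\subset\fg^H_{\geq1}$ define a \emph{Fourier--Jacobi coefficient} $\cF^{\fri}_{H,\varphi}[\eta]$ of an automorphic function $\eta$. The pair is \emph{neutral} if it comes from an $\mathfrak{sl}_2$-triple. The orbits $\Gamma\varphi$ with a non-zero neutral coefficient form the global wave-front set $\WO(\eta)$, and its maximal elements form the Whittaker support $\WS(\eta)$.

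Given $\varphi$, choose an $\mathfrak{sl}_2$-triple for it and a maximal $\K$-split torus $\bA$ of the centralizer of the triple. Let $\bM$ be the centralizer of $\bA$ in $\bG$. We call $\varphi$ \emph{$\K$-distinguished} if $\bM=\bG$, and \emph{principal in a Levi} (PL) if $\varphi$ is a regular nilpotent element of $\fm^*$. All orbits of $\GL_n$ are PL, and so are the minimal and next-to-minimal orbits of split simply-laced groups \cite{Red}.

For an embedding $\sigma\colon\K\to\C$ put $\fg_\sigma=\fg\otimes_{\K,\sigma}\C$, and let $\OO_\sigma(\varphi)$ be the complex orbit of $\varphi$. If $\pi$ is an irreducible automorphic representation, the associated variety of its annihilator in $\cU(\fg_\sigma)$ is the closure of one nilpotent orbit $\OO_\sigma(\pi)$.

A function $\Phi$ on $G$ has \emph{finite rank at a place $\nu$} if it is a finite sum of products $a(g_\nu)b(g^\nu)$, where $g^\nu$ is the component of $g$ away from $\nu$. We call it \emph{quasi-Eulerian} if
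\begin{equation}\label{eq:qE}
\Phi(g)=\lambda\Bigl(\prod_\nu f_\nu(g_\nu)\Bigr),
\end{equation}
where the $f_\nu$ take values in a finite-dimensional commutative $\C$-algebra $R$, almost all $f_\nu$ equal $1$ on $\bG(\fo_\nu)$, and $\lambda\in R^*$. For $R=\C$ this is an Euler product and for $R=\C^r$ it is a sum of $r$ of them. Non-reduced $R$ allows for derivatives of Euler products in a parameter.

\begin{maintheorem}[Criterion for Eulerianity, \S\ref{subsec:crit}]\label{thm:A}
Let $\pi$ be an irreducible automorphic representation of $G$, and let $\varphi$ be PL with $\Gamma\varphi\in\WO(\pi)$. The following are equivalent.
\begin{enumerate}
\item Some non-zero neutral coefficient $\cF^{\fri}_{h,\varphi}[\eta]$, $\eta\in\pi$, has finite rank at some place.
\item Every Fourier--Jacobi coefficient $\cF^{\fri}_{H,\varphi}[\eta]$, $\eta\in\pi$, neutral or not, is quasi-Eulerian.
\item $\Gamma\varphi\in\WS(\pi)$.
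\item All of $\WO(\pi)$ lies in the Zariski closure of the orbit of $\varphi$.
\item $\OO_\sigma(\pi)=\OO_\sigma(\varphi)$ for some $\sigma$.
\item $\OO_\sigma(\pi)=\OO_\sigma(\varphi)$ for every $\sigma$.
\end{enumerate}
\end{maintheorem}

Thus a neutral coefficient of a non-maximal PL orbit does not factorize at even one place. Ginzburg \cite{Gi} conjectured that the maximal orbit of $\pi$ is geometrically unique, a statement whose $p$-adic analogue is false \cite{Ts}. The implication (iii)$\Rightarrow$(iv) proves the conjecture whenever one maximal orbit is PL.

Theorem~\ref{thm:A} rests on two results that hold for all orbits. The hidden symmetry theorem of \cite{Eul} says that unipotent elements of the stabilizer fix a maximal coefficient. The reductive stabilizer generates only a small part of the finite $W$-algebra of $\varphi$, and the whole algebra acts on a neutral coefficient by left-hand derivatives.

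\begin{maintheorem}[Hidden symmetry, \S\ref{subsec:hidden}]\label{thm:B}
Let $\eta$ be an automorphic function and $(h,\varphi)$ a neutral pair. Assume that $\Gamma\varphi\in\WS(\eta)$, or that some Fourier--Jacobi coefficient of $\eta$ for $(h,\varphi)$ has finite rank at some place. Let $\fri$ be $\bA$-stable, and let $\cW$ be the finite $W$-algebra of $\fg_\sigma$ defined by $\fri$. Then every element of $\cW$ of non-zero $\bA$-weight annihilates $\cF^{\fri}_{h,\varphi}[\eta]$.
\end{maintheorem}

\begin{maintheorem}[Local--global principle, \S\ref{subsec:LG}]\label{thm:C}
Let $\pi$ be an irreducible automorphic representation with $\Gamma\varphi\in\WO(\pi)$, and suppose that a non-zero $\eta\in\pi$ satisfies the assumption of Theorem~\ref{thm:B}. Fix $\sigma$ and let $\OO_M$ be the orbit of $\varphi$ in $\fm_\sigma^*$. Then $\OO_\sigma(\pi)$ contains a nilpotent orbit $\OO'_M\subset\fm_\sigma^*$ such that
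\[
\OO_M\subset\overline{\OO'_M}\qquad\text{and}\qquad
\dim\OO_\sigma(\pi)-\dim\OO_\sigma(\varphi)=\dim\OO'_M-\dim\OO_M .
\]
\end{maintheorem}

So any gap between the local and the global orbit lies inside $\bM$. If $\OO_\sigma(\pi)$ is regular for one $\sigma$, then every orbit in $\WS(\pi)$ is $\K$-distinguished. If $\varphi$ is PL there is no gap. The same is often true for other orbits: in $E_8$ we obtain equality for the split forms of $55$ of the $70$ orbits (\S\ref{subsec:ex}).

\begin{maincorollary}[\S\ref{subsec:cusp}]\label{cor:D}
Let $\eta$ be a cusp form and $(H,\varphi)$ any Whittaker pair. If $\cF^{\fri}_{H,\varphi}[\eta]$ is non-zero and has finite rank at some place, then $\varphi$ is $\K$-distinguished. On $\GL_n$, the only non-zero Eulerian Fourier--Jacobi coefficients of cusp forms are therefore generic Whittaker coefficients.
\end{maincorollary}

\begin{maincorollary}[\S\ref{subsec:small}]\label{cor:E}
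Let $\bG$ be semisimple. There is an ideal of finite codimension in the center of $\cU(\fg\otimes_\Q\C)$ that annihilates every automorphic function $\eta$ for which all orbits in $\WO(\eta)$ are PL and rigid. This applies to all minimal and next-to-minimal automorphic functions on split $E_7$ and $E_8$.
\end{maincorollary}

In the string theory setting of \cite{Eul}, Corollary~\ref{cor:E} says that the restrictions on instanton charges already force the differential equations.

\begin{remark}
Two things are not proved here. First, one cannot always take $R=\C$ in Theorem~\ref{thm:A} (see \S\ref{subsec:ex}), and we do not decide when one can. Second, we do not know whether (iii) forces the orbit to be maximal at the finite places too.
\end{remark}

\begin{remark}
We use the root exchange of Ginzburg, Rallis and Soudry \cite{GRS} and the deformation of Whittaker pairs from \cite{GGS1,GGS2,Red}. Given these, (iii)$\Rightarrow$(ii) is a fairly direct extension of the transfer theorem of \cite{Eul}. The main new implications are (i)$\Rightarrow$(vi) and (iii)$\Rightarrow$(vi). They come from carrying the whole module of left-hand derivatives of a coefficient through the deformation, in two opposite directions. This is close in spirit to Losev's comparison of Whittaker modules with category $\mathcal O$ for $W$-algebras \cite{Lo2}. Earlier results on the stabilizer of a maximal coefficient are in \cite{JLS,GGS2}. In particular, Corollary~\ref{cor:D} is the analogue for factorizable coefficients of the theorem in \cite{GGS2} that maximal orbits of cusp forms are $\K$-distinguished.
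\end{remark}

After the preliminaries in \S\ref{sec:prel}, we set up the deformation and prove Theorem~\ref{thm:B} in \S\ref{sec:gen}. Theorems~\ref{thm:C} and~\ref{thm:A} are proved in \S\ref{sec:LG}. The corollaries and examples are in \S\ref{sec:app}.

\section{Preliminaries}\label{sec:prel}

\subsection{Fourier coefficients}
Call a function on $G$ \emph{tame} if it is smooth, right-invariant under an open compact subgroup of $\bG(\A_{\rm fin})$, and there is an $N$ such that each of its right derivatives is $O(\|g\|^N)$. An \emph{automorphic function} is a tame left $\Gamma$-invariant function. Automorphic forms are as in \cite{BJ}, and they are tame. An irreducible automorphic representation is an irreducible submodule of the space of automorphic forms.

We identify $\fg^*$ with $\fg$ by an invariant form and write $f$ for the element corresponding to $\varphi$. For $S\in\fg$ with $\ad S$ diagonalizable over $\Q$, let $\fg^S_a$, $\fg^S_{>a}$, etc.\ be the corresponding sums of eigenspaces. The pair $(S,\varphi)$ is a \emph{Whittaker pair} if $f\in\fg^S_{-2}$. The radical of the form $\omega(X,Y)=\varphi([X,Y])$ on $\fg$ is the stabilizer $\fg_\varphi$, and $\omega$ pairs $\fg^S_a$ with $\fg^S_{2-a}$. If $(e,h,f)$ is an $\mathfrak{sl}_2$-triple, then $\fg_\varphi\subset\fg^h_{\le0}$.

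Fix a non-trivial character $\chi$ of $\K\backslash\A$. An $\omega$-isotropic subspace $\fc$ with $\fg^S_{>1}\subset\fc\subset\fg^S_{\ge1}$ is a subalgebra, and $\chi_\varphi(c)=\chi(\varphi(\log c))$ is a character of $C=\Exp\fc(\A)$. Put
\[
\cF^{\fc}[\eta](g)=\int_{(C\cap\Gamma)\backslash C}\eta(cg)\chi_\varphi(c)^{-1}\,dc .
\]
This function lies in the space $\cC(\fc)$ of tame functions with $\Psi(cg)=\chi_\varphi(c)\Psi(g)$ for $c\in C$. When $\fc$ is maximal isotropic, it is the Fourier--Jacobi coefficient $\cF^{\fc}_{S,\varphi}[\eta]$. Its vanishing does not depend on the maximal isotropic subspace (Lemma~\ref{lem:exch} below), and is equivalent to that of the coefficient $\cF_{S,\varphi}[\eta]$ of \cite{Eul}, which is a sum of its left translates.

We order rational orbits as in \cite{Eul,Red}. If $\Gamma\varphi<\Gamma\varphi'$, then the closure of $\OO_\sigma(\varphi')$ properly contains that of $\OO_\sigma(\varphi)$. If $\pi$ is irreducible, each $\cF^\fc$ is zero or injective on $\pi$, so $\WO(\eta)=\WO(\pi)$ for all non-zero $\eta\in\pi$. We quote two results.

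\begin{theorem}[{\cite[Lemma 2.13, Theorem 2.16]{Eul}}, based on \cite{GGS1,Red}]\label{thm:quote}
\leavevmode
\begin{enumerate}
\item If $(H,\varphi)$ is a Whittaker pair, then $H=h+Z_0$, where $(h,\varphi)$ is neutral and $Z_0$ is rational semisimple and commutes with $h$ and $\varphi$.
\item Let $\eta$ be an automorphic function with $\Gamma\varphi\in\WS(\eta)$. Let $(H,\varphi)$ and $(S,\varphi)$ be Whittaker pairs with $[H,S]=0$ and $\fg_\varphi\cap\fg^H_{\ge1}\subset\fg^{S-H}_{\ge0}$. For maximal isotropic $\fri\subset\fg^H_{\ge1}$ and $\fri'\subset\fg^S_{\ge1}$,
\[
\cF^{\fri}[\eta](g)=\int_{(\fri/\fri\cap\fri')(\A)}\cF^{\fri'}[\eta](e^xg)\,dx .
\]
\end{enumerate}
\end{theorem}

For a function $\Phi$ on $G$, let $\cV_\nu(\Phi)$ be the span of its slices $g_\nu\mapsto\Phi(g_\nu g^\nu)$. Then $\Phi$ has finite rank at $\nu$ if and only if $\dim\cV_\nu(\Phi)<\infty$. Quasi-Eulerian functions have finite rank at every place, and they form a vector space.

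\subsection{Finite $W$-algebras}\label{subsec:W}
Fix $\sigma$ and put $\cU=\cU(\fg_\sigma)$, with center $\cZ$. The complexified Lie algebra of $\bG(\K\otimes\mathbb R)$ is $\bigoplus_{\sigma'}\fg_{\sigma'}$, so $\cU$ acts on smooth functions in two ways. We write $u\Phi$ for the action derived from $\Phi\mapsto\Phi(x^{-1}\,\cdot\,)$, and $\rho(u)\Phi$ for the one derived from right translation. If $u\mapsto u^\top$ is the antipode, then
\begin{equation}\label{eq:LR}
(u\Phi)(g)=\bigl(\rho(\Ad(g)^{-1}u^\top)\Phi\bigr)(g).
\end{equation}
Both actions preserve tameness. There is a constant $\kappa\neq0$, depending only on $\chi$ and $\sigma$, such that $\xi\Psi=\kappa\varphi(\xi)\Psi$ for $\Psi\in\cC(\fc)$ and $\xi\in\fc_\sigma$.

Let $(h,\varphi)$ be neutral, let $\fri\subset\fg^h_{\geq1}$ be maximal isotropic and $\bA$-stable, and put $\OO=\OO_\sigma(\varphi)$. With $\fri_\chi=\{\xi-\kappa\varphi(\xi):\xi\in\fri_\sigma\}$, set
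\[
Q=\cU/\cU\fri_\chi,\qquad \cW=Q^{\ad\fri},\qquad \cS=\kappa f+\fg_\sigma^e .
\]
The algebra $\cW$ acts on $\cC(\fri)$ and is graded by $\bA$-weights. We write $\V(\cdot)$ for the associated variety of an ideal, and use the following facts.
\begin{enumerate}[label=\textnormal{(W\arabic*)}]
\item For the Kazhdan filtration, $\gr\cW=\C[\cS]$, compatibly with $\bA$. An orbit $\OO'$ that meets $\cS$ contains $\OO$ in its closure, and $\OO'\cap\cS$ has dimension $\dim\OO'-\dim\OO$. See \cite{GG}.
\item The functor $\Sk(E)=Q\otimes_\cW E$ is an equivalence from $\cW$-modules to $\cU$-modules on which $\fri_\chi$ is locally nilpotent (Skryabin). Also, $\gr Q$ is the tensor product of $\C[\cS]$ and a positively graded polynomial ring in $\frac12\dim\OO$ variables \cite{GG}. Hence $\GK\Sk(E)\le\GK E+\frac12\dim\OO$ for finitely generated $E$.
\item There is an order-preserving map $\cI\mapsto\cI^\dagger$ from two-sided ideals of $\cW$ to those of $\cU$, with $\Ann\Sk(E)=(\Ann E)^\dagger$ and $\V(\cI)\subset\V(\cI^\dagger)$. See \cite[Theorem 1.2.2]{Lo1}.
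\item A prime ideal of $\cW$ containing a maximal ideal of $\cZ$ is primitive. This is Losev's appendix to \cite{ES}, which applies because the nilpotent part of $\cS$ has finitely many symplectic leaves. Moreover $\cW\cong\cW^{\rm op}$, by \cite[\S2]{BGK}.
\item The quotient of $\cW$ by the ideal generated by all elements of non-zero $\bA$-weight is a quotient of the $W$-algebra of $(\fm_\sigma,\varphi)$, see \cite{BGK,Lo2}. If $\varphi$ is PL, the latter is commutative by Kostant's theorem.
\end{enumerate}

\section{General results}\label{sec:gen}

\subsection{Root exchange}
Fix a Whittaker pair $(S,\varphi)$. An \emph{exchange} replaces $\fa=\fc+\K X$ by $\fb=\fc+\K Y$. Here $\fc\supset\fg^S_{>1}$ is isotropic, and $X,Y\in\fg^S_1$ are orthogonal to $\fc$ and satisfy $\omega(X,Y)=1$. Exchanges are reversible.

Any two maximal isotropic subspaces $\fri\ne\fri'$ are joined by a chain of exchanges. Indeed, take $Y\in\fri'\cap\fg^S_1$ outside $\fri$ and $\fc=\fri\cap Y^\perp$. Then $\fc+\K Y$ has a larger intersection with $\fri'$ than $\fri$ does. If both subspaces are stable under a semisimple element $Z$ that fixes $(S,\varphi)$ and has rational eigenvalues, we can take $X,Y$ to be eigenvectors of $Z$, with opposite eigenvalues. We then call the exchange \emph{homogeneous}.

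Parts (i) and (ii) of the next lemma are the usual root exchange.

\begin{lemma}\label{lem:exch}
For $\Psi\in\cC(\fa)$ the function $y\mapsto\Psi(e^{yY}g)$ on $\A$ is Schwartz--Bruhat, locally uniformly in $g$. Put $T\Psi(g)=\int_\A\Psi(e^{yY}g)\,dy$.
\begin{enumerate}
\item $T$ is injective, and $T\Psi$ is $\chi_\varphi$-equivariant under $\Exp\fb(\A)$.
\item $T\cF^\fa[\eta]=\cF^\fb[\eta]$.
\item If $u\in\cU$ and both $\Psi$ and $u\Psi$ lie in $\cC(\fa)$, then
\[
T(u\Psi)=u'\,T\Psi,\qquad\text{where}\quad u'=\sum_{m\ge0}\frac{1}{\kappa^m m!}\,(\ad Y)^m(u)\,X^m .
\]
\item If $\Psi$ has finite rank at $\nu$, or is quasi-Eulerian, then the same holds for $T\Psi$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Psi^y(g)=\Psi(e^{yY}g)$. The commutator of $e^{xX}$ and $e^{yY}$ lies in $C$, where $\chi_\varphi$ takes the value $\chi(xy)$ on it. So
\begin{equation}\label{eq:Heis}
\Psi^y(e^{xX}g)=\chi(-xy)\Psi^y(g).
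\end{equation}
Taking $x\in\A_{\rm fin}$ small shows that the finite part of $y$ is confined to a compact set. Differentiating in $x$ shows that the product of $\Psi^y(g)$ and any polynomial in $y_\infty$ is the value at $e^{yY}g$ of a right derivative of $\Psi$, which is independent of $y$. The same is true of derivatives in $y$. The first claim now follows from tameness.

(i) Conjugation by $e^{yY}$ preserves $(C,\chi_\varphi)$, which gives the equivariance. By \eqref{eq:Heis}, the function $x\mapsto T\Psi(e^{xX}g)$ is the Fourier transform of $y\mapsto\Psi^y(g)$. So $T$ is injective.

(ii) Fourier expansion along $X$ gives $\cF^\fc[\eta](g)=\sum_{\gamma\in\K}\cF^\fa[\eta](e^{\gamma Y}g)$. Replace $g$ by $e^{yY}g$ and integrate over $\K\backslash\A$.

(iii) We have $(u\Psi)^y=\bigl(e^{-\sigma(y_\infty)\ad Y}u\bigr)\Psi^y$, and \eqref{eq:Heis} gives $X\Psi^y=-\kappa\,\sigma(y_\infty)\Psi^y$. Hence $(u\Psi)^y=u'\Psi^y$. Now integrate over $y$.

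(iv) The local integral $T_\nu$ over $\K_\nu$ converges on $\cV_\nu(\Psi)$. Suppose $\Psi=\sum a_i(g_\nu)b_i(g^\nu)$, where the $a_i$ form a basis of $\cV_\nu(\Psi)$. Each $b_i$ is then a linear combination of slices of $\Psi$, so the two factors can be integrated separately. This proves the first assertion.

Now let $\Psi$ have the form \eqref{eq:qE}. Extend $T_\nu$ to the span of $\cV_\nu(\Psi)$ and the coordinates of $f_\nu$, by letting it be the identity on a complement of $\cV_\nu(\Psi)$. At almost all $\nu$, \eqref{eq:Heis} shows that $\Psi^y(g)$ vanishes for $g_\nu\in\bG(\fo_\nu)$ unless $y_\nu\in\fo_\nu$. At these places $T_\nu$ does not change the restriction of a function to $\bG(\fo_\nu)$, so $T_\nu f_\nu=1$ there. For a given $g$ it follows that $T\Psi(g)$ is obtained by applying $\bigotimes_{\nu\in\Sigma}T_\nu$ to the restriction of $\Psi$ to $\prod_{\nu\in\Sigma}\bG(\K_\nu)$, for any large finite $\Sigma$. This restriction lies in $\bigotimes_{\nu\in\Sigma}\cV_\nu(\Psi)$. Therefore $T\Psi(g)=\lambda\bigl(\prod_\nu(T_\nu f_\nu)(g_\nu)\bigr)$.
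\end{proof}

\subsection{Deformation of Whittaker pairs}\label{subsec:def}
Let $(H,\varphi)$ be a Whittaker pair and write $H=h+Z_0$ as in Theorem~\ref{thm:quote}. Then $Z_0$ centralizes the triple $(e,h,f)$. Central elements play no role, so we may assume that $Z_0\in X_*(\bA)\otimes\Q$.

Call $Z\in X_*(\bA)$ \emph{adapted to $H$} if $\fg^Z_0=\fm$ and $\fg^Z_{<0}\subset\fg^{Z_0}_{\le0}$. Such elements exist. If $H=h$, only the first condition is needed, and $-Z$ is adapted along with $Z$.

Fix an adapted $Z$ and put $H_t=H+tZ$ for rational $t\ge0$. On $\fg^Z_{\le0}$ the eigenvalues of $H_t$ are at most those of $h$. So
\begin{equation}\label{eq:dom}
\fg_\varphi\cap\fg^{H_t}_{\ge1}\subset\fg^Z_{>0}.
\end{equation}
Decompose $\fg^{H_t}_1=\fx_t\oplus\fm^h_1\oplus\fy_t$ into the parts of negative, zero and positive $Z$-weight. By \eqref{eq:dom}, the radical of $\omega$ on $\fg^{H_t}_1$ is $\fy_t\cap\fg_\varphi$. The spaces $\fx_t$ and $\fy_t$ are isotropic and orthogonal to $\fm^h_1$. Fix a Lagrangian subspace $\fl\subset\fm^h_1$.

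Let $t_1<\dots<t_n$ be the positive values of $t$ with $\fx_t+\fy_t\ne0$, and let $t_0=0$. Put
\[
\fri_j=\fg^{H_{t_j}}_{>1}+\fl+\fy_{t_j},\qquad
\fw_j=\fy_{t_j}\cap\fg_\varphi,\qquad \Phi_j=\cF^{\fri_j}[\eta].
\]
These subspaces are $\bA$-stable, and they have the following properties.
\begin{itemize}
\item $\fri_j$ is maximal isotropic in $\fg^{H_t}_{\ge1}$ for $t_j\le t<t_{j+1}$, where $t_{n+1}=\infty$.
\item For $j\ge1$ we have $\fri_{j-1}=\fg^{H_{t_j}}_{>1}+\fl+\fx_{t_j}$. So $\fri_{j-1}+\fw_j$ and $\fri_j$ are both maximal isotropic in $\fg^{H_{t_j}}_{\ge1}$.
\item $\fri_n=\fm^h_{>1}+\fl+\fu$, where $\fu=\fg^Z_{>0}$. So $\Phi_n$ is a coefficient along $\bM$ of the constant term $\eta_P$, where $\mathbf P=\bM\mathbf U$ is the parabolic subgroup defined by $Z$.
\end{itemize}

\begin{definition}
We say that $\eta$ is \emph{stable along $(H,Z)$} if $\Phi_{j-1}$ is left-invariant under $\Exp\fw_j(\A)$ for $j=1,\dots,n$.
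\end{definition}

In that case $\Phi_{j-1}=\cF^{\fri_{j-1}+\fw_j}[\eta]$. Hence \emph{every Fourier--Jacobi coefficient for $(H,\varphi)$ is joined to $\Phi_n$ by a chain of the operators $T$}.

\begin{proposition}\label{prop:stable}
Suppose that $\Gamma\varphi\in\WS(\eta)$, or that some Fourier--Jacobi coefficient of $\eta$ for $(H,\varphi)$ has finite rank at some place. Then $\eta$ is stable along $(H,Z)$ for every adapted $Z$.
\end{proposition}

\begin{proof}
Let $\Gamma\varphi\in\WS(\eta)$. By \eqref{eq:dom}, Theorem~\ref{thm:quote}(ii) applies to $H_s$ and $H_{s'}$ for $s<t_j<s'$ close to $t_j$. It gives
\[
\Phi_{j-1}(g)=\int_{\fx_{t_j}(\A)}\Phi_j(e^xg)\,dx .
\]
The function $\Phi_j$ is left-invariant under $\Exp\fw_j(\A)$. Since $\fw_j\subset\fg_\varphi$, commutators of this group with $e^x$ lie in the kernel of $\chi_\varphi$ on $\Exp\fri_j(\A)$. So $\Phi_{j-1}$ is invariant as well.

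Now assume finite rank at $\nu$. By Lemma~\ref{lem:exch}, $\Phi_0$ has finite rank at $\nu$. It suffices to show that if $\Phi=\Phi_{j-1}$ has finite rank at $\nu$, then it is invariant under $\Exp\fw(\A)$, where $\fw=\fw_j$. For then $\Phi_j$ has finite rank at $\nu$ by the same lemma, and we can use induction.

The function $\Phi$ is left $\bA(\K)$-invariant. Therefore $\cV=\cV_\nu(\Phi)$ is stable under left translation by $\bA(\K)\subset\bA(\K_\nu)$. This subgroup is dense because $\bA$ is split, and $\cV$ is a finite-dimensional space of continuous functions. So $\cV$ is stable under $\bA(\K_\nu)$.

For each $g$, the function $w\mapsto\Phi(e^wg)$ is smooth on $\fw(\K)\backslash\fw(\A)$. It has an absolutely convergent expansion
\[
\Phi(e^wg)=\sum_{\psi\in\fw^*(\K)}c_\psi(g)\chi(\psi(w)).
\]
Consequently, for any $a\in\cV$ and any $g_\nu$, the function $w\mapsto a(e^wg_\nu)$ on $\fw(\K_\nu)$ is an absolutely convergent sum of characters whose frequencies lie in the countable set $\fw^*(\K)$. Such an expansion is unique.

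Suppose $c_\psi(g)\neq0$ for some $\psi\ne0$. Let $a$ be the slice of $\Phi$ through $g$, and let $b\in\bA(\K_\nu)$. Then $a'=a(b^{-1}\,\cdot\,)$ lies in $\cV$, and $w\mapsto a'(e^wbg_\nu)$ has $b\psi$ as a frequency. So $\bA(\K_\nu)\psi\subset\fw^*(\K)$. But this orbit is uncountable, since all $Z$-weights of $\fw$ are positive. Hence only $\psi=0$ contributes.
\end{proof}

\subsection{Hidden symmetry}\label{subsec:hidden}
Let $\cU_{>0}$ be the sum of the eigenspaces of $\ad Z$ in $\cU$ with positive eigenvalue. For a $Z$-stable isotropic subspace $\fc$ put
\[
E(\fc)=\cC(\fc)\cap\cU_{>0}\,\cF^\fc[\eta].
\]
For a homogeneous exchange, the element $u'$ in Lemma~\ref{lem:exch}(iii) lies in $\cU_{>0}$ whenever $u$ does. So $T$ maps $E(\fa)$ injectively into $E(\fb)$. As exchanges are reversible,
\begin{equation}\label{eq:Eexch}
E(\fa)=0\iff E(\fb)=0 .
\end{equation}

\begin{proposition}\label{prop:E}
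If $\eta$ is stable along $(H,Z)$, then $E(\fri_0)=0$.
\end{proposition}

\begin{proof}
We show that $E(\fri_j)=0$ by descending induction. By the Poincar\'e--Birkhoff--Witt theorem, $\cU_{>0}\subset\cU\fu_\sigma$. Since $\fu_\sigma$ annihilates $\Phi_n$, we have $E(\fri_n)=0$.

Suppose that $E(\fri_j)=0$. By \eqref{eq:Eexch}, $E(\fri_{j-1}+\fw_j)=0$. Let $\Psi=u\Phi_{j-1}$ be a non-zero element of $E(\fri_{j-1})$.

The group $\Exp\fw_j(\A)$ normalizes $\Exp\fri_{j-1}(\A)$ and fixes its character, and $\fw_j$ has positive $Z$-weights. So $(\fw_j)_\sigma$ preserves $E(\fri_{j-1})$. By stability it annihilates $\Phi_{j-1}$. For $w_1,\dots,w_m\in(\fw_j)_\sigma$ we therefore get
\[
w_1\cdots w_m\Psi=(\ad w_1\cdots\ad w_m\,u)\,\Phi_{j-1}.
\]
This vanishes for large $m$, because each $\ad w_i$ raises $Z$-weights and preserves the standard filtration of $\cU$. Replacing $\Psi$ by a longest non-zero product, we may assume that $(\fw_j)_\sigma\Psi=0$.

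The actions of $(\fw_j)_{\sigma'}$ for $\sigma'\ne\sigma$, and of $\Exp\fw_j(\A_{\rm fin})$, commute with $\cU$. So they are trivial on $\Psi$, as they are on $\Phi_{j-1}$. Thus $\Psi$ is invariant under $\Exp\fw_j(\A)$. Since $\Phi_{j-1}=\cF^{\fri_{j-1}+\fw_j}[\eta]$, this means that $\Psi\in E(\fri_{j-1}+\fw_j)=0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $x\in\cW$ have $\bA$-weight $\alpha\ne0$. As the pair is neutral, we can choose an adapted $Z$ with $\alpha(Z)>0$. Propositions~\ref{prop:stable} and~\ref{prop:E} give $E(\fri_0)=0$, and \eqref{eq:Eexch} gives $E(\fri)=0$. The element $x$ has a representative in $\cU_{>0}$ and preserves $\cC(\fri)$. So $x\,\cF^\fri[\eta]\in E(\fri)=0$.
\end{proof}

\section{The local--global principle}\label{sec:LG}

\subsection{Primitive ideals}
Let $\pi$ be an irreducible automorphic representation, and let $\cJ\subset\cU$ be its annihilator. Two-sided ideals of $\cU$ are stable under $\Ad\bG(\C)$. So the image of $\pi$ under such an ideal is a submodule, and so is the space of vectors that it kills. In particular $\cJ$ is prime. It contains a maximal ideal of $\cZ$, so it is primitive, and $\V(\cJ)=\V(\cJ^\top)$ is the closure of a single orbit $\OO_\sigma(\pi)$ by \cite{Jo}.

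\begin{lemma}\label{lem:ann}
Let $(h,\varphi)$ be neutral, let $\eta\in\pi$, and suppose $\Phi=\cF^\fri_{h,\varphi}[\eta]\ne0$. Then $\cW$ has a primitive ideal $\cP\supset\Ann_\cW(\cW\Phi)$ with $\cP^\dagger=\cJ^\top$. In particular $\OO_\sigma(\varphi)\subset\overline{\OO_\sigma(\pi)}$.
\end{lemma}

\begin{proof}
By \eqref{eq:LR}, a two-sided ideal $\cJ_1$ annihilates $\cU\Phi$ if and only if $\rho(\cJ_1^\top)\Phi=0$. Since $\cF^\fri$ is injective on $\pi$, this is equivalent to $\rho(\cJ_1^\top)\eta=0$, and hence to $\cJ_1^\top\subset\cJ$. So $\Ann(\cU\Phi)=\cJ^\top$. By (W2) we have $\cU\Phi\cong\Sk(\cW\Phi)$. By (W3), the ideal $\cI=\Ann(\cW\Phi)$ then satisfies $\cI^\dagger=\cJ^\top$.

For any two ideals, $\cI_1^\dagger\cI_2^\dagger\subset(\cI_1\cI_2)^\dagger$. This follows from (W3) by applying the exact functor $\Sk$ to the submodule $\cI_2/\cI_1\cI_2$ of $\cW/\cI_1\cI_2$. As $\cW$ is noetherian, $\cI$ contains a product of primes that contain $\cI$. Since $\cJ^\top$ is prime, one of them, say $\cP$, has $\cP^\dagger=\cJ^\top$. It is primitive by (W4). The last assertion, which is Matumoto's inclusion, follows from (W1) and (W3).
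\end{proof}

The next lemma says that primitive ideals are admissible in the sense of \cite[Theorem 1.2.2]{Lo1}. It may be known to experts, but we include a proof.

\begin{lemma}\label{lem:dim}
If $\cP\subset\cW$ is primitive, then $\dim\V(\cP^\dagger)=\dim\V(\cP)+\dim\OO$.
\end{lemma}

\begin{proof}
Put $B=\cW/\cP$ and $d=\GK B=\dim\V(\cP)$. Choose an anti-automorphism $\tau$ of $\cW$ and let $\cP'=\tau^{-1}(\cP)$, so that $\dim\V(\cP')=d$. By (W1) and (W3),
\begin{equation}\label{eq:lower}
\dim\V(\cP^\dagger)\ge d+\dim\OO,\qquad \dim\V(\cP'^\dagger)\ge d+\dim\OO .
\end{equation}

The algebra $\cW\otimes\cW$ is the $W$-algebra of $\fg_\sigma\oplus\fg_\sigma$ at $(\varphi,\varphi)$. It acts on $B$ by $(a\otimes b)x=ax\tau(b)$, and this cyclic module has Gelfand--Kirillov dimension $d$. We claim that its annihilator is $\cP\otimes\cW+\cW\otimes\cP'$.

Let $N$ be a faithful simple $B$-module. It has countable dimension, so its endomorphisms are scalars. Suppose that $a_i,b_i\in B$ satisfy $\sum a_ixb_i=0$ for all $x\in B$, and let $v\in N$. By the density theorem, $x$ can act on the span of the vectors $b_iv$ by an arbitrary linear map to $N$. Hence $\sum a_i\otimes b_iv=0$ in $B\otimes N$. As $v$ is arbitrary, $\sum a_i\otimes b_i=0$, which proves the claim.

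Thus $B$ has the same annihilator as $\cW/\cP\boxtimes\cW/\cP'$. By (W3), the annihilator of $\Sk(B)$ is $\cP^\dagger\otimes\cU+\cU\otimes\cP'^\dagger$. The Bernstein--Gabber inequality \cite[Chapter 9]{KL} states that $\dim\V(\Ann L)\le2\GK L$ for every finitely generated module $L$ over a reductive Lie algebra. Together with (W2) it gives
\[
\dim\V(\cP^\dagger)+\dim\V(\cP'^\dagger)\le2\GK\Sk(B)\le2(d+\dim\OO).
\]
So both inequalities in \eqref{eq:lower} are equalities.
\end{proof}

\subsection{Archimedean wave-front sets}\label{subsec:LG}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Choose $\fri$ to be $\bA$-stable and put $\Phi=\cF^\fri_{h,\varphi}[\eta]\ne0$. Let $\cW_\alpha$ be the weight spaces of $\cW$. For $\alpha\ne0$, Theorem~\ref{thm:B} gives
\[
\cW_\alpha\cW\Phi=\cW_\alpha\cW_0\Phi\subset\cW_\alpha\Phi=0 .
\]
So the ideal $\cP$ of Lemma~\ref{lem:ann} contains every $\cW_\alpha$ with $\alpha\neq0$. By (W1), $\V(\cP)$ is then fixed pointwise by $\bA$. With (W3) this gives
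\[
\V(\cP)\subset\overline{\OO_\sigma(\pi)}\cap\cS\cap\fm_\sigma .
\]

By Lemma~\ref{lem:dim}, $\V(\cP)$ has dimension $\delta=\dim\OO_\sigma(\pi)-\dim\OO$. By (W1), $\OO_\sigma(\pi)$ meets $\cS$ in dimension $\delta$, and the orbits in its boundary meet $\cS$ in smaller dimension. Therefore $\OO_\sigma(\pi)\cap\cS\cap\fm_\sigma$ has dimension $\delta$.

Now $\OO_\sigma(\pi)\cap\fm_\sigma$ is a finite union of nilpotent orbits of $\fm_\sigma$. One of them, $\OO'_M$, meets $\cS\cap\fm_\sigma$ in dimension $\delta$. But $\cS\cap\fm_\sigma$ is the Slodowy slice to $\OO_M$ in $\fm_\sigma$. So (W1), applied to $\fm_\sigma$, shows that $\OO_M\subset\overline{\OO'_M}$ and $\delta=\dim\OO'_M-\dim\OO_M$.
\end{proof}

\subsection{The criterion for Eulerianity}\label{subsec:crit}
Let $\varphi$ be PL. Then $\bM$ and $\bG$ are quasi-split. In the notation of \S\ref{subsec:def}, $\fm^h_1=0$ and $\fri_n$ is the nilradical of a Borel subalgebra. The function $\Phi_n$ is the generic Whittaker coefficient along $\bM$ of $\eta_P$.

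\begin{lemma}\label{lem:Whit}
If $\varphi$ is PL and $\eta$ lies in an irreducible automorphic representation $\pi$, then $\Phi=\Phi_n$ is quasi-Eulerian.
\end{lemma}

\begin{proof}
We first show that $\Phi$ has finite rank at every place $\nu$. We may assume $\eta=\eta_\nu\otimes\eta^\nu$. The slice of $\Phi$ through $g^\nu$ is determined by the linear form $v\mapsto\cF^{\fri_n}[v\otimes\eta^\nu](g^\nu)$ on $\pi_\nu$, and depends linearly on it. At archimedean $\nu$ this uses that the slice is real analytic. The linear form is equivariant under the unipotent radical of the Borel subgroup, or under its Lie algebra if $\nu$ is archimedean. Such forms make up a finite-dimensional space. For finite $\nu$ this follows from the finite length of the Jacquet module along $\mathbf P$ and the uniqueness of Whittaker models on $\bM$. For archimedean $\nu$ it holds because $\pi_\nu$ is finitely generated over the enveloping algebra of the nilradical \cite{CO}.

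Let $\Sigma$ be a finite set of places, containing the archimedean ones, outside which all the data are unramified. Put $G_\Sigma=\prod_{\nu\in\Sigma}\bG(\K_\nu)$. The spherical Hecke algebra $\cH=\bigotimes_{\nu\notin\Sigma}\cH_\nu$ of $\bM(\A^\Sigma)$ acts by right convolution on the restrictions of $\eta_P$ and $\Phi$ to $G_\Sigma\times\bM(\A^\Sigma)$. As $k$ runs over a maximal compact subgroup of $G$, the functions $m\mapsto\eta_P(mk)$ span a finite-dimensional space of automorphic forms on $\bM(\A)$. By Harish-Chandra's finiteness theorem \cite{BJ} and the Iwasawa decomposition, $\cH$ acts on $\Phi$ through a finite-dimensional quotient $R$.

For $\nu\notin\Sigma$ let $R_\nu$ be the image of $\cH_\nu$ in $R$. Consider the spherical Whittaker functions $W$ on $\bM(\K_\nu)$ on which $\cH_\nu$ acts through $R_\nu$. The map sending $W$ to the linear form $r\mapsto(rW)(1)$ on $R_\nu$ is injective. Indeed, its kernel is an $R_\nu$-module, and it contains no eigenvector because a non-zero spherical Whittaker eigenfunction does not vanish at $1$ \cite{CS}. Hence for each $m\in\bM(\K_\nu)$ there is $r_m\in R_\nu$ with $W(m)=(r_mW)(1)$ for all such $W$. We take $r_1=1$.

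For each $g_\nu$ choose an Iwasawa decomposition $g_\nu=umk$, with $m=1$ if $g_\nu\in\bG(\fo_\nu)$, and put $f_\nu(g_\nu)=r_m$. Let $(r_i)$ be a basis of $R$ with dual basis $(\lambda_i)$. Treating the places one at a time, we get
\[
\Phi(g)=\sum_i\lambda_i\Bigl(\prod_{\nu\notin\Sigma}f_\nu(g_\nu)\Bigr)\,(r_i\Phi)(g_\Sigma).
\]
Each function $(r_i\Phi)(g_\Sigma)$ is a finite linear combination of functions $\Phi(g_\Sigma m)$ with $m\in\bM(\A^\Sigma)$. By the first paragraph it lies in $\bigotimes_{\nu\in\Sigma}\cV_\nu(\Phi)$, so it is a finite sum of products of local functions. Thus $\Phi$ is quasi-Eulerian.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Assume (iii). By Proposition~\ref{prop:stable}, every Fourier--Jacobi coefficient $\cF^\fri_{H,\varphi}[\eta]$ is obtained from a function $\Phi_n$ by a chain of exchanges. Lemmas~\ref{lem:Whit} and~\ref{lem:exch} give (ii). Since $\Gamma\varphi\in\WO(\pi)$, (ii) implies (i).

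Assume (i) and apply Theorem~\ref{thm:C} for any $\sigma$. The orbit $\OO_M$ is regular, so $\OO'_M=\OO_M$ and $\OO_\sigma(\pi)=\OO_\sigma(\varphi)$. This is (vi), which implies (v).

The last assertion of Lemma~\ref{lem:ann}, applied to each orbit in $\WO(\pi)$, shows that (v) implies (iv). Finally (iv) implies (iii), because a larger rational orbit has a strictly larger complex closure.
\end{proof}

\section{Applications and examples}\label{sec:app}

\subsection{Cusp forms}\label{subsec:cusp}

\begin{proof}[Proof of Corollary~\ref{cor:D}]
By Proposition~\ref{prop:stable}, the given coefficient is joined to $\Phi_n$ by a chain of exchanges. So $\Phi_n\ne0$, and hence $\eta_P\ne0$. As $\eta$ is cuspidal, $\bM=\bG$. In $\mathfrak{gl}_n$ the $\K$-distinguished elements are the regular nilpotent ones, and for them $H-h$ is central.
\end{proof}

\subsection{Small representations}\label{subsec:small}
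Recall that a complex nilpotent orbit is \emph{rigid} if it is not induced from a proper Levi subalgebra. By Premet \cite{Pr}, if $\fg$ is semisimple and $\OO$ is rigid, then the largest commutative quotient $\cW^{\rm ab}$ of $\cW$ is finite-dimensional.

\begin{proof}[Proof of Corollary~\ref{cor:E}]
It suffices to treat each $\sigma$ separately. For a rigid orbit $\OO$ let $\fz_\OO$ be the kernel of $\cZ\to\cW^{\rm ab}$. Let $\fz_d$ be the intersection of the $\fz_\OO$ over the rigid orbits of dimension $d$, or $\cZ$ if there are none. These ideals have finite codimension. So does $\fz=\prod_{d=0}^{\dim\fg}\fz_d$, since $\cZ$ is finitely generated.

Suppose that all orbits in $\WO(\eta)$ are PL, rigid, and of dimension at most $d$. If $\Gamma\varphi\in\WO(\eta)$ has dimension $d$, it lies in $\WS(\eta)$. By Theorem~\ref{thm:B} and (W5), $\cW$ acts on the module generated by $\cF^\fri_{h,\varphi}[\eta]$ through $\cW^{\rm ab}$.

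For $z\in\fz_d$, the function $z\eta=\rho(z^\top)\eta$ is automorphic, $\WO(z\eta)\subset\WO(\eta)$, and
\[
\cF^\fri_{h,\varphi}[z\eta]=z\,\cF^\fri_{h,\varphi}[\eta]=0 .
\]
So all orbits in $\WO(z\eta)$ have dimension less than $d$. By descending induction, every element of $\fz\eta$ has empty wave-front set, and therefore vanishes.

In split $E_7$ and $E_8$ the orbits $0$, $A_1$ and $2A_1$ are rigid, and all their rational forms are PL \cite{Red}.
\end{proof}

\begin{remark}
Under the equivalent conditions of Theorem~\ref{thm:A}, (W5) shows that the ideal $\cP$ of Lemma~\ref{lem:ann} has codimension one. So $\cJ^\top$ is the annihilator of $\Sk(E)$ for a one-dimensional $\cW$-module $E$. If the orbit is also rigid and $\bG$ is semisimple, only finitely many annihilators are possible.
\end{remark}

\subsection{Examples}\label{subsec:ex}

\subsubsection{Type $E_8$}
For $x\in\fm_\sigma$ put
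\[
\epsilon(x)=\dim\bG(\C)x-\dim\bM(\C)x=\operatorname{rank}\bigl(\ad x\text{ on }\fg_\sigma/\fm_\sigma\bigr).
\]
This function does not increase under specialization, and Theorem~\ref{thm:C} says that it takes the same value on $\OO'_M$ and $\OO_M$. Suppose that $\epsilon$ is strictly larger on each nilpotent orbit immediately above $\OO_M$. Then $\OO'_M=\OO_M$. So conditions (iii)--(vi) of Theorem~\ref{thm:A} are equivalent for $\varphi$, and each follows from (i).

Let $\bG$ be split of type $E_8$, and let the centralizer of the triple of $\varphi$ be split, so that $\bM$ is its Bala--Carter Levi subgroup. The hypothesis holds vacuously for the $41$ orbits that are regular in a Levi subgroup. It also holds for the $14$ orbits in Table~\ref{tab:E8}, whose entries are taken from \cite[Chapter 13]{Ca}. In each of these cases there is one orbit immediately above $\OO_M$. The dimensions differ by $2$ in $\bM$, and by more than $2$ in $\bG$.

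\begin{table}[ht]
\centering
\caption{Orbits of $E_8$ that are not PL and satisfy the local--global principle. Here $d$ is the dimension of the orbit, and $d'$ is the dimension of the $\bG$-orbit through the next orbit of $\bM$.}\label{tab:E8}
\begin{tabular}{lcc@{\qquad}lcc}
\toprule
Orbit & $d$ & $d'$ & Orbit & $d$ & $d'$\\
\midrule
$D_4(a_1)+A_1$&176&184&$D_6(a_2)$&204&210\\
$D_4(a_1)+A_2$&184&198&$D_6(a_1)$&210&216\\
$D_5(a_1)$&190&200&$D_7(a_2)$&216&222\\
$D_5(a_1)+A_1$&196&208&$D_7(a_1)$&222&226\\
$D_5(a_1)+A_2$&202&214&$E_7(a_3)$&220&224\\
$E_6(a_3)+A_1$&204&208&$E_7(a_2)$&224&228\\
$E_6(a_1)+A_1$&218&222&$E_7(a_1)$&228&232\\
\bottomrule
\end{tabular}
\end{table}

\subsubsection{Type $C_2$}
Two examples on $\Sp_4$ show the limits of Theorem~\ref{thm:A}.

Consider the spherical Eisenstein series induced from the character $|\cdot|^s$ of the Klingen parabolic subgroup, for generic $s$. It has no generic Whittaker coefficient. Its constant term along the Siegel parabolic subgroup is a sum of two Eisenstein series on $\GL_2$, with parameters $(s,-1)$ and $(-s,-1)$. So the split form of the orbit $(2^2)$ is maximal, and $\Phi_n$ is a sum of two Euler products whose central characters differ at every place. It is quasi-Eulerian but not Eulerian.

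Next let $\K$ be real quadratic. Take a cuspidal representation that is a holomorphic discrete series at one real place and a generic discrete series at the other. Such representations arise from Poincar\'e series. The two orbits $\OO_\sigma(\pi)$ are $(2^2)$ and $(4)$, so no orbit in $\WS(\pi)$ satisfies (vi). The local--global principle therefore needs a hypothesis on $\varphi$.

\end{document}
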